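# $\mathbb Z_p$-localization along a resonance line, and a Birkhoff–Lewis theorem without twist

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ be a non-resonant elliptic closed orbit of a nondegenerate Reeb flow on the standard sphere $S^{2n-1}$. We prove that, unless the flow has exactly $n$ simple closed orbits, infinitely many simple closed orbits have action and index within bounded distance of the line along which the iterates of $x$ run. We assume no twist condition, convexity, index bound or symmetry. A version of the theorem holds for degenerate flows with isolated closed orbits.

The main construction is the *core* of a filtered homology theory, its part near one line in the action–degree plane. For odd primes $p$ the core satisfies a Smith inequality of its own, however many orbits lie away from the line. The equivariant $p$-th power map and the expansion of a torus under multiplication by $p$ then show that certain iterates of $x$ define almost invertible classes.

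## 1. Introduction

### 1.1. Background and main results

Let $\Sigma\subset\mathbb C^n$, $n\ge2$, be a smooth compact star-shaped hypersurface with its Reeb flow. A simple closed orbit $y$ has period $A_y$ and mean index $\Delta(y)$. Its Conley–Zehnder index differs from $\Delta(y)$ by at most $n-1$.

A simple closed orbit $x$ is *elliptic* if its linearized return map is symplectically conjugate to $\operatorname{diag}(e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_{n-1}})$. It is *non-resonant* if $c\cdot\theta\notin\mathbb Z$ for every nonzero $c\in\mathbb Z^{n-1}$. It is *positively non-resonant* if this holds for the nonzero $c$ with nonnegative entries. Put $\rho=\Delta(x)/A_x$. A simple closed orbit $y$ is an *$R$-companion* of $x$ if
$$|\Delta(y)-\rho A_y|\le R .$$

The Birkhoff–Lewis theorem [BL, Mo] produces infinitely many closed orbits from a non-resonant elliptic one, provided its normal form has nondegenerate twist. An irrational ellipsoid has no twist and only $n$ simple closed orbits, and so do Katok's ergodic examples [Ka]. We show that, in terms of action and index, flows with exactly $n$ orbits are the only exceptions.

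**Theorem 1.1** (Companions of an elliptic orbit). *Let $\Sigma$ be nondegenerate, and suppose that its number of simple closed orbits, finite or infinite, is different from $n$. Then every non-resonant elliptic orbit has infinitely many $R$-companions for some $R$.*

Equivalently, finiteness of the set of simple orbits in each strip around one line forces the entire flow to have exactly $n$ of them. No bound is assumed on the number of orbits away from the line. In particular, on a nondegenerate hypersurface with infinitely many closed orbits, the ratio $\Delta/A$ of every non-resonant elliptic orbit is the limit of the ratios of a sequence of distinct simple orbits.

We deduce this from a statement that allows degeneracy. Say that $\Sigma$ has *isolated orbits* if only finitely many closed orbits have period below any given bound. A closed orbit, simple or not, is *visible* if its rational local homology is nonzero.

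**Theorem 1.2** (Dichotomy). *Let $\Sigma$ have isolated orbits, and let $x$ be a positively non-resonant elliptic orbit. Then at least one of the following holds.*

1. *For some $R$, the orbit $x$ has infinitely many $R$-companions.*
2. *The visible closed orbits have distinct periods, and the $j$-th of them has local homology $\mathbb Q$ in degrees $n+2j-1$ and $n+2j$ and zero otherwise. They are iterates of finitely many simple orbits, at least $n$ in number, all with $\Delta/A=\rho$.*

The $n$-or-$\infty$ conjecture [CGG1] predicts that every star-shaped hypersurface has exactly $n$ or infinitely many simple closed orbits. Theorem 1.1 implies it for nondegenerate flows with a non-resonant elliptic orbit. Theorem 1.2 gives the lower bound $n$ for every flow with a positively non-resonant one. We do not prove the conjecture in general, since we cannot produce the elliptic orbit. We also give no estimate for $R$, and we do not claim that the companions are close to $x$ in $\Sigma$.

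### 1.2. The almost invertible class

*The algebraic target.* We use graded vector spaces $X_t$, $t\in\mathbb R$, which model Floer homology at slope $t$. They have a product $X_s\otimes X_t\to X_{s+t}$ and a unit $1\in X_0$. Suppose that all the angles $k\theta_j$ are small and positive modulo $1$. Then $x^k$ is a candidate for a class $\sigma_T\in X_T$, where $T=kA_x$. We want a class $\tau\in X_{-T+\varepsilon}$ with $\sigma_T\tau=1$. Multiplication by $\sigma_T$ then embeds all of $X_t$ in the part of $X_{t+T}$ near the line of slope $\rho$, which the companions control.

*The obstruction.* Local computations determine $\sigma_T\cdot x^l$ as long as no angle of $x^l$ is pushed through zero. Invertibility requires a nonzero product across the point where all the angles cross zero together.

*The idea.* Record the angles and periods of the orbits on the line as a point of a torus. Then $\sigma_T$ acts by a small translation, and the equivariant $p$-th power acts by multiplication by $p$. On some small open set the translation maps on local homology have constant rank. Multiplication by $p$ spreads this property to every generic point. A class killed by $x^l$ near the crossing point was born at a generic point, so it can be carried across.

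### 1.3. Related work

Our starting point is the odd-primary localization theorem of Bao, Lawson and Mak [BLM], which extends that of Seidel and Smith [SS]. We follow their principle of passing to a finite model to which classical Smith theory applies. We also use, as they do, the complex structure that an odd-order action puts on normal bundles. Here the group rotates loops, and their theorem is not used.

The equivariant power map is due to Seidel [Se] and Shelukhin–Zhao [SZ]; for its compatibility with products see Wilkins [Wi]. Shelukhin [Sh] combined Smith inequalities with a bound on bar lengths. Çineli, Ginzburg and Gürel brought this method to Reeb flows [CGG1]. For dynamically convex flows they obtained $n$ closed orbits, and one-dimensional filtered symplectic homology when the orbits are finite in number. They continue this work in [CGG2, CGG3]; in [CGG3] they show that such finite-orbit flows have two irrationally elliptic orbits. Our use of the intervals $p^jI$ in Subsection 2.3 follows [CGG1].

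Recurrence of indices goes back to Long and Zhu [LZ], and the ratios $\Delta/A$ to Ekeland and Hofer [EH]. For lower bounds under weaker index conditions see [DLLW, FZ]. Nonzero products of iterates with extremal index appear in [GH, CGG4]. Our model is a variant of the generating-function homology of Givental, Théret and Allais [Gi, Th, Al].

### 1.4. Organization

Section 2 proves Theorem 1.2, and Section 3 deduces Theorem 1.1. Appendix A constructs the model and proves its properties.

## 2. Smith theory along a resonance line

*Roadmap.* After the setup there are four stages.

- **Stage I** (2.2–2.3). We define the core and prove its Smith inequality.
- **Stage II** (2.4). We construct a multiplicative family of classes $\sigma_T$.
- **Stage III** (2.5). We show that these classes act with locally constant rank.
- **Stage IV** (2.6). We invert them and pass from the core to the whole theory.

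*Order of choices.* The orbits on the line determine a torus, and the torus determines which primes $p$ are allowed. We then fix $p$. Lower bounds on actions are chosen last and may depend on $p$.

### 2.1. Setup

Assume that $\Sigma$ has isolated orbits. For $k\ne0$, the iterate $y^k$ has action $kA_y$ and mean index $k\Delta(y)$. Its lower and upper Conley–Zehnder indices are $\mu_\pm(y^k)$, and its nullity is $\mu_+-\mu_-$. For a nondegenerate orbit we write $\mu$. A nondegenerate iterate is *good* if its index has the parity of $\mu(y)$.

Let $\operatorname{Spec}$ be the discrete set consisting of $0$ and all these actions. Let $A_{\min}$ be the least period. Coefficients lie in a field $\mathbb F$ of characteristic different from $2$. The next three propositions are proved in Appendix A.

**Proposition 2.1** (Global structure). *There are finite-dimensional graded spaces $X_t$ and windows $X_{(s,t]}$, with the exact triangles of a filtration, such that:*

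- **(G1)** *$X_{(s,t]}=0$ if $(s,t]$ misses $\operatorname{Spec}$. For $0\le t<A_{\min}$, $X_t$ is spanned by a class $1$ of degree $n$. For $-A_{\min}<t<0$, it is spanned by a class $\mathrm{pt}$ of degree $-n$.*
- **(G2)** *There is an associative product $X_s\otimes X_t\to X_{s+t}$ of degree $-n$, commutative up to sign, with unit $1$. It acts on windows and respects the exact triangles.*
- **(G3)** *There is $C>0$ such that every continuation map $X_t\to X_{t+C}$ is zero.*
- **(G4)** *For $t\notin\operatorname{Spec}$ and small $\delta>0$, the product $X_t\otimes X_{-t-\delta}\to X_{-\delta}$ is a perfect pairing.*

Write $X_{a-}=X_{a-\eta}$ and $L_a=X_{(a-\eta,a]}$ for small $\eta>0$. Let $\partial\colon L_a\to X_{a-}$ be the connecting map.

**Proposition 2.2** (Local structure).

- **(L1)** *For $a\neq0$, $L_a$ is the sum of the local homologies $L(y^k)$ of the orbits of action $a$. The space $L(y^k)$ lies in degrees*
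$$[\mu_-(y^k),\,\mu_+(y^k)+1]\subset[k\Delta(y)-n+1,\ k\Delta(y)+n].$$
*In degree $\mu_++1$ it is zero or is spanned by a top class $\hat y^k$, defined up to sign. A nondegenerate $y^k$ has $L(y^k)=0$ unless it is good. If it is good, $L(y^k)$ has a basis $\check y^k,\hat y^k$ in degrees $\mu,\mu+1$.*
- **(L2)** *Let $l>0$, and suppose $y^{lk}$ and $y^k$ have equal nullity. Then $L(y^{lk})$, with degrees counted from $\mu_-(y^{lk})$, depends only on $y^k$ and the parity of $l$.*
- **(L3)** *Let $a,b,a+b\ne0$. The product $L_a\otimes L_b\to L_{a+b}$ vanishes on iterates of distinct simple orbits. If $\hat y^k,\hat y^l$ exist and*
$$\mu_+(y^{k+l})=\mu_+(y^k)+\mu_+(y^l)-(n-1),$$
*then $\hat y^k\hat y^l=\pm\hat y^{k+l}$. If the three iterates are also nondegenerate, then $\hat y^k\check y^l=\pm\check y^{k+l}$.*

Now let $p$ be an odd prime, $G=\mathbb Z_p$ and $\mathbb F=\mathbb F_p$. For a complex $K$ of $\mathbb F[G]$-modules, put $H^h(K)=H^{-*}(G;K)$. This is a module over $H^*(G)=\mathbb F[u]\otimes\Lambda[\vartheta]$, and $u$ lowers degree by $2$. Inverting $u$ gives the Tate homology $\widehat H(K)$. We use the same symbol for a homology group and its chain complex.

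**Proposition 2.3** (Equivariant structure). *The complexes and triangles above are $G$-equivariant, and $G$ acts trivially on homology.*

- **(E1)** *A homogeneous class $\alpha\in X_t$ defines $P(\alpha)\in H^h(X_{pt})$, of degree $p|\alpha|-(p-1)n$. A class in $X_{(t-\eta,t]}$ likewise defines a class for $X_{(pt-\eta,pt]}$. The map $P$ is natural. In Tate homology it is linear on each degree, and $P(\mathrm{pt})$ is a generator.*
- **(E2)** *A homogeneous class $\beta\in X_T$ defines a $G$-map $S_\beta$ that raises action by $pT$. It induces multiplication by $\pm\beta^p$ on homology, and $S_\beta P(\alpha)=\pm P(\beta\alpha)$.*
- **(E3)** *Suppose $y^{pk}$ and $y^k$ have equal nullity. Then $H^h(L(y^{pk}))$ is free on classes $\operatorname{Th}\alpha$, with $\alpha$ in a basis of $L(y^k)$, where $\operatorname{Th}$ raises degree by $\mu_-(y^{pk})-\mu_-(y^k)$. Moreover*
$$P(\alpha)=c\,u^e\operatorname{Th}\alpha+(\text{multiples of }\operatorname{Th}\alpha',\ \ \alpha'\in L(y^k),\ |\alpha'|<|\alpha|),\qquad c\neq0 .$$
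- **(E4)** *If $p\nmid k$, then $u$ acts by zero on $H^h(L(y^k))$. The image of $H^h(L(y^k))\to L(y^k)$ contains the top class, if there is one. For nondegenerate $y^k$ this image is zero in degree $\mu(y^k)$.*

### 2.2. The core and the torus of positions

For the rest of Section 2, $x$ is as in Theorem 1.2, and **for every $R$ it has finitely many $R$-companions**. Let $\mathcal Y$ be the finite set of simple orbits with $\Delta(y)=\rho A_y$.

For $y\notin\mathcal Y$, the difference $\Delta(y^k)-\rho kA_y$ grows linearly in $k$. Fix $R$. By (L1), if $|a|$ is large, every orbit of action $a$ with local homology in a degree within $R$ of $\rho a$ is an iterate of a member of $\mathcal Y$.

All windows below have length at most $C+2$. Put $R_0=n+|\rho|(C+2)$. For each $R>R_0$ and all large $|t|$, a window $X_{(s,t]}$ vanishes in the degrees $j$ with
$$R_0<|j-\rho t|\le R. \tag{2.1}$$
The same is true of $X_t$, which injects into $X_{(t-C,t]}$ by (G3).

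The *core*, written with a superscript $\rho$, is the part in degrees $|j-\rho t|\le R_0$. At chain level it is the canonical truncation to these degrees, so it is again a complex of $\mathbb F[G]$-modules. The gaps (2.1) become arbitrarily wide, which has three consequences at large action.

- Exact triangles induce exact triangles of cores.
- A map induces a map of cores if its degree differs by a bounded amount from $\rho$ times its shift of action.
- For $\alpha$ in a core, the degree of $P(\alpha)$ is within a bound, depending on $p$, of $\rho pt$. So $P(\alpha)$ lifts uniquely to the truncation that discards the degrees below the lower gap. It then projects to $H^h$ of the core. This class is natural and satisfies (E2).

The space $L^\rho_a$ is the sum of the $L(y^k)$ with $y\in\mathcal Y$. By (L2), all cores have uniformly bounded dimension.

Choose $N$ so that every root of unity among the eigenvalues of the orbits in $\mathcal Y$ has order dividing $N$. Let $\Omega$ consist of the numbers $1/(2NA_y)$ and $\theta/A_y$, where $y\in\mathcal Y$ and $e^{2\pi i\theta}$ runs over the unit eigenvalues of $y$ with $\theta$ irrational. The *position* of $t\in\mathbb R$ is
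$$[t]=(t\omega)_{\omega\in\Omega}\in(\mathbb R/\mathbb Z)^\Omega .$$
The closure of the set of positions is a torus $\mathbb T$. The *wall* $\mathbb T_y$ is the closure of $[A_y\mathbb Z]$, or equivalently the kernel of the character $\chi_y([t])=t/A_y$. Walls are transverse to the flow $t\mapsto[t]$ and may be disconnected.

A point $g\in\mathbb T_y$ is *generic* if both of the following hold:

- it lies on no wall $\mathbb T_{y'}$ with $A_{y'}/A_y$ irrational;
- its coordinates $\theta/A_{y'}$ are nonzero whenever $A_{y'}/A_y$ is rational.

Every $[kA_y]$ with $k\ne0$ is generic. If $g\in\mathbb T_y$ and $pg$ is generic, then so is $g$. By Bott's iteration formula [Lo], $\mu_\pm(y^k)-k\Delta(y)$ is, for $k>0$, a function of $[kA_y]$. This function is piecewise affine, and its jumps occur only where some irrational $k\theta$ crosses an integer. In particular it is continuous at generic points.

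Fix an odd prime $p>2|\mathcal Y|$ that divides none of the following: $N$; the numerators and denominators of the rational ratios $A_y/A_{y'}$; the numbers of components of the walls. All large primes qualify. Take $\mathbb F=\mathbb F_p$.

Let $\mathfrak t$ be the Lie algebra of $\mathbb T_x$. If $T\in A_x\mathbb Z$ and $[T]$ is near $0$, let $\xi(T)\in\mathfrak t$ be the small lift of $[T]$. Let $k_y(T)\in2N\mathbb Z$ be the integer nearest to $T/A_y$.

**Lemma 2.4** (Residues). *Let $O\subset\mathfrak t$ be a nonempty open set of small vectors. For each $y\in\mathcal Y$, forbid two residues modulo $p$. Then the times $T$ with $\xi(T)\in O$ and no $k_y(T)$ forbidden are relatively dense in $\mathbb R$.*

*Proof.* The $p$-th roots of a point of $O$ form an affine space over $\mathbb F_p$. If $[T/p]$ is near one of them, that root determines $k_y(T)$ modulo $p$. This residue is a nonconstant affine function of the root, because $\chi_y$ is not divisible by $p$. Since $p>2|\mathcal Y|$, some root avoids all forbidden values. The flow visits each neighborhood of that root at a relatively dense set of times, and a small adjustment puts $T$ in $A_x\mathbb Z$. ∎

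### 2.3. The Smith inequality for the core

Put $D(t)=\dim X^\rho_t$ for large $t$.

**Lemma 2.5** (Smith inequality). *For large $t$ we have $D(pt)\ge D(t)$. If equality holds, then $H^h(X^\rho_{pt})$ is free over $H^*(G)$ and maps onto $X^\rho_{pt}$.*

*Proof.* We may assume $t\notin\operatorname{Spec}$. Let $\alpha_i$ be a homogeneous basis of $X_t^\rho$. By (G4), choose homogeneous $\beta_j$ with $\beta_j\alpha_i=\delta_{ij}\,\mathrm{pt}$.

The map $S_{\beta_j}$ sends $X_{pt}$ to $X_{-p\delta}$, whose homology lies in one degree. The corresponding source degree is at bounded distance from $\rho pt$. Hence, after we discard the degrees below the lower gap, $S_{\beta_j}$ factors through the core. In Tate homology,
$$S_{\beta_j}P(\alpha_i)=\pm\delta_{ij}P(\mathrm{pt}).$$
So the $P(\alpha_i)$ span a free summand of $\widehat H(X^\rho_{pt})$.

The Tate spectral sequence starts from a free module of rank $D(pt)$, which gives the inequality. In case of equality this spectral sequence degenerates. So does the one for $H^h$, since its $E^2$-page injects into that of the Tate spectral sequence. ∎

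Choose an open interval $I$ of large times on which $D$ takes its maximal value $D_{\max}$. Then $D=D_{\max}$ on every $p^jI$. The freeness assertion holds on $p^jI$ for $j\ge1$.

**Lemma 2.6** (Births and deaths). *Let $y\in\mathcal Y$, $p\nmid k$ and $a=kA_y\in p^jI$ with $j\geq1$. If $\hat y^k$ exists, then $\partial\hat y^k=0$. If $y^k$ is nondegenerate and good, then $\partial\check y^k\ne0$.*

*Proof.* By (E4), $\hat y^k$ lifts to an equivariant class killed by $u$. The boundary of this class lies in the free module $H^h(X^\rho_{a-})$, so it vanishes.

Every class of $X^\rho_a$ has an equivariant lift. By (E4), its image in $L_a$ therefore has no component along $\check y^k$. Exactness gives $\partial\check y^k\neq0$. ∎

### 2.4. Translation classes

Choose real representatives of the angles of $x$ so that
$$\Delta(x)=2\sum_j\theta_j,\qquad \mu(x^k)=\sum_j\bigl(2\lfloor k\theta_j\rfloor+1\bigr).$$
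All iterates of $x$ are nondegenerate and good.

Project $\mathfrak t$ to the coordinates $\theta_j/A_x$. The image is the annihilator of the lattice $\{c:c\cdot\theta\in\mathbb Q\}$. By positive non-resonance and Gordan's theorem, it contains a vector with positive entries.

The differences $k_yA_y-k_{y'}A_{y'}$, and the small representatives of the angles $k_y\theta$ modulo $1$, are linear functions of $\xi(T)$. Choose a nonempty open convex cone $\mathcal C\subset\mathfrak t$ on which each of these functions is positive, negative or identically zero, and on which the angles of $x$ are positive. Write $\lambda<\lambda'$ if $\lambda'-\lambda\in\mathcal C$.

Let $T$ be large, with $\xi(T)\in\mathcal C$ small. Let $d=d(T)$ be the even integer nearest to $\rho T$. Then $\hat x^{k_x}$ has degree $d+n$. By (L1), this is the largest degree possible for any $L(y^{k_y})$ with $y\in\mathcal Y$.

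Let $\mathcal M$ be the set of $y\in\mathcal Y$ such that $k_yA_y\le T$ and $L(y^{k_y})$ is nonzero in degree $d+n$. By (L2) and Bott's formula, $\mathcal M$ does not depend on $T$. A *lift* of $\hat y^{k_y}$ is a class in $X_{k_yA_y}$ whose image in local homology is $\pm\hat y^{k_y}$. We also regard lifts as classes in $X_T$.

Let $\mathcal S$ be the set of such $T$ for which all these classes, $y\in\mathcal M$, have lifts. By (L3), a product of lifts is a lift. So $\mathcal S$ is closed under addition as long as $\xi$ remains small.

**Lemma 2.7** (Existence of lifts). *Let $\lambda\in\mathcal C$ be small. Every sufficiently large $T\in A_x\mathbb Z$ with $\xi(T)$ sufficiently near $\lambda$ lies in $\mathcal S$. Moreover $\rho>0$.*

*Proof.* Let $J$ be the middle third of $I$. There is a finite set of integers $\nu\ge2$ for which the intervals $\nu p^jJ$ cover a half-line. Choose $\nu$ and $j$ with $T/\nu\in p^jJ$.

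By Lemma 2.4, choose $T_1,\dots,T_{\nu-1}$ at bounded distance from $T/\nu$, with positions near $\lambda/\nu$ and with all $k_y(T_i)$ prime to $p$. Use the second forbidden residue for $T_{\nu-1}$ to ensure that the remainder $T_\nu=T-\sum_{i<\nu}T_i$ has the same properties. Each $T_i$ lies in $\mathcal S$ by Lemma 2.6, and hence so does $T$.

A lift of $\hat x^{k_x}$ dies by time $T+C$. So there is local homology of degree $d+n+1$ at an action in $(T,T+C]$. It belongs to the core, and (L1) then forces $\rho>0$. ∎

**Lemma 2.8** (Multiplicative lifts). *After decreasing the bound on $|\xi|$, there are lifts $\sigma_T$ of $\hat x^{k_x}$, for $T\in\mathcal S$, such that $\sigma_T\sigma_{T'}=\pm\sigma_{T+T'}$.*

*Proof.* Since $\rho>0$, the only local classes of degree $d+n$ in $(T-C,T]$ are those indexed by $\mathcal M$, and there are none of degree $d+n+1$. So any choice of lifts is a basis of $X_T$ in degree $d+n$.

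List $\mathcal M$ as $y_1,\dots,y_l$ by increasing action, with $y_l=x$. Let $V^i_T$ be the span of the first $i$ lifts. If $j<i$, the product of lifts for $y_j$ and $y_i$ lies in $V^{i-1}_{T+T'}$. This follows from the action filtration, together with (L3) when the two actions agree.

We construct lifts $e_i(T)$ inductively so that
$$e_j(T')e_i(T)=0\quad(j<i),\qquad e_i(T)e_i(T')=\pm e_i(T+T').$$
Take any lift $e$ for $y_i$ at time $T$. For $j<i$, the class $e_j(T')e$ lies in $V^{i-1}_{T+T'}$ and is killed by every $e_{j'}$ with $j'<i$ and $j'\ne j$. It is therefore a multiple of $e_j(T+T')$. We make it zero by subtracting a multiple of $e_j(T)$ from $e$.

The product commutes, and multiplication by $e_j$ is injective on multiples of $e_j$. So the vanishing for one $T'$ implies it for all $T'$. The corrected lift is the only one, up to sign, that is killed by $e_1,\dots,e_{i-1}$. This uniqueness gives the second identity.

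At each of the finitely many steps we decrease the bound on $|\xi|$, so that all sums used remain in range. Put $\sigma_T=e_l(T)$. ∎

### 2.5. Stability under translation

Fix $g\in\mathbb T$ and $s<t$ such that $g+[s]$ and $g+[t]$ lie on no wall. An *index* is a large real number $a$ with $[a]=g+\lambda(a)$ for a small $\lambda(a)\in\mathfrak t$. Put
$$M(a)=X^\rho_{(a+s,\,a+t]}.$$
Write $a\prec a'$ if $a'-a\in\mathcal S$. In that case $\sigma_{a'-a}$ maps $M(a)$ to $M(a')$.

By Lemma 2.7, the indices with $\lambda(a)<\lambda$ form a directed set. Define
$$M_\lambda=\varinjlim_{\lambda(a)<\lambda}M(a).$$
These spaces have bounded dimension, and there are maps $M_\lambda\to M_{\lambda'}$ for $\lambda<\lambda'$. The transition maps compose correctly only up to sign. We compute limits along cofinal chains, so all induced maps are defined up to sign. This does not affect kernels, ranks or exactness.

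**Proposition 2.9** (Stability). *Suppose that the flow segment from $g+[s]$ to $g+[t]$ meets the walls only at generic points. Then $M_\lambda\to M_{\lambda'}$ is an isomorphism for all sufficiently small $\lambda<\lambda'$.*

Direct limits are exact. By the five lemma it suffices to treat a short segment through one generic point of a wall $\mathbb T_y$. Then $M(a)=L^\rho_b$, where $b$ is the nearby multiple of $A_y$.

Projection along the flow identifies $\mathfrak t$ with the Lie algebra of $\mathbb T_y$ and carries the order with it. We therefore index by $b\in A_y\mathbb Z$ and write $\sigma_{b,b'}\colon L^\rho_b\to L^\rho_{b'}$ for the transition maps. For $h$ near a generic point of $\mathbb T_y$, let $\mathcal L_h$ be the limit over the nearby $[b]<h$.

On a component of $\mathbb T_y$, the set of orbits $y'\in\mathcal Y$ that have an iterate of action $b$ is constant. For an integer $r$, a *color* is a family $\kappa=(r_{y'})$ of nonnegative integers with sum $r$. The splitting of $L^\rho_b$ by orbits splits $\Lambda^rL^\rho_b$ by colors. The *$\kappa$-block* of $\sigma_{b,b'}$ is the component of $\Lambda^r\sigma_{b,b'}$ from color $\kappa$ to color $\kappa$.

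**Lemma 2.10** (Passing to $p$-th iterates). *Let $g\in\mathbb T_y$ with $pg$ generic. Let $b\prec b'$ be large, with positions sufficiently near $g$. If the $\kappa$-block of $\sigma_{b,b'}$ is nonzero, then so is that of $\sigma_{pb,pb'}$.*

*Proof.* Let $T\in\mathcal S$ define $\sigma_{b,b'}$, and put $o=|T-(b'-b)|$. Fix a small $\eta>0$ depending on $g$. We may assume that $o$ is much smaller than $\eta/p$.

The window $(b-\eta,b+o]$ has core $L^\rho_b$, and its translate by $T$ has core $L^\rho_{b'}$. The windows to which $P$ maps them have cores $L^\rho_{pb}$ and $L^\rho_{pb'}$. By the choice of $p$, the orbits in the last two are exactly the $p$-th iterates of those in the first two, and nullities are unchanged. So (E3) applies.

Work in Tate homology modulo $\vartheta$, using the bases $\operatorname{Th}\alpha$. By (E2), the matrix of $S_{\sigma_T}$ is
$$\pm P_{b'}\,\sigma_{b,b'}\,P_b^{-1}.$$
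By (E3), $P_b$ and $P_{b'}$ are triangular with respect to $|\alpha|$, with invertible diagonal entries. Also $\sigma_{b,b'}$ is homogeneous of degree $d$. Hence a nonzero $r\times r$ minor of $\sigma_{b,b'}$ gives a minor $c\,u^e$ of $S_{\sigma_T}$, with $c\ne0$, in the same rows and columns.

Take such a minor in the $\kappa$-block. Let $z$ and $z'$ be the iterates of one orbit $y'$ with actions $b$ and $b'$. The integers
$$\mu_-(z')-\mu_-(z)-d,\qquad \mu_-(z'^{\,p})-\mu_-(z^p)-pd$$
are small, because $\mu_--\Delta$ is continuous at $g$ and at $pg$. Both are therefore zero.

The rows and columns of the minor have the same color. So their total degrees after applying $\operatorname{Th}$ differ by $rpd$, which is the degree of $\Lambda^rS_{\sigma_T}$. Thus $e=0$, and the minor remains nonzero modulo $(u,\vartheta)$. Modulo this ideal, $S_{\sigma_T}$ is multiplication by $\pm\sigma_T^p=\pm\sigma_{pT}$. ∎

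*Proof of Proposition 2.9.* Fix a component of $\mathbb T_y$. Let $r$ be the largest rank of a map $\mathcal L_h\to\mathcal L_{h'}$, with $h<h'$ near a generic point of that component. Each $\mathcal L_{h'}$ is the image of some such map, so $\dim\mathcal L_{h'}\le r$. It suffices to show that these maps have rank at least $r$ near every generic point. We may assume $r>0$.

*Step 1: an open set of constant rank.* Choose $h_0<h_1$ realizing $r$. Put $U=\{h:h_0<h<h_1\}$ and $W=\mathcal L_{h_1}$. For $h\in U$ the map $\mathcal L_h\to W$ is an isomorphism.

For $[b]<h_1$, let $\pi_b\colon L^\rho_b\to W$ be the canonical map. Choose $b_0$ with $[b_0]<h_0$ and $\pi_{b_0}$ onto, and choose a section $\iota$ of $\pi_{b_0}$. For large $b$ with $[b]\in U$, put $\iota_b=\sigma_{b_0,b}\,\iota$. Then $\pi_b\iota_b=\pm\mathrm{id}$.

Fix such a $b$, and let $b'\to\infty$ with $[b']$ tending to a point of $U$ above $[b]$. The kernel of $\pi_b$ already dies at some index below that point. So eventually
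$$\sigma_{b,b'}=\pm\iota_{b'}\pi_b. \tag{2.2}$$

*Step 2: a single color.* Since $\Lambda^r(\pi_b\iota_b)\ne0$, there is a color in which both $\Lambda^r\iota_b$ and $\Lambda^r\pi_b$ have nonzero components. Assign one such color to $b$. If $b$ and $b'$ in (2.2) both have color $\kappa$, then the $\kappa$-block of $\sigma_{b,b'}$ is nonzero.

For each color, the limit points of the positions of large indices of that color form a closed subset of $U$. These finitely many sets cover $U$. So one of them, with color $\kappa$, contains a nonempty open set $U'$.

*Step 3: expansion.* Choose a large power $q$ of $p$ that is congruent to $1$ modulo the number of components of $\mathbb T_y$. Then $qU'$ is the whole component. Write a given generic point as $g=qg_0$ with $g_0\in U'$. The points $g_0,pg_0,\dots,qg_0$ are all generic.

Take $h_-<h<h'<h_+$ very near $g$, and put $g_\pm=g_0+(h_\pm-g)/q\in U'$. Choose a large index $b$ of color $\kappa$ with position very near $g_-$. Choose indices $b'\to\infty$ of color $\kappa$ with positions tending to $g_+$. By Step 2 and repeated use of Lemma 2.10, the map $\sigma_{qb,qb'}$ has rank at least $r$.

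Any fixed index with position below $h'$ eventually precedes $qb'$. Hence $L^\rho_{qb}\to\mathcal L_{h'}$ has rank at least $r$. This map factors through $\mathcal L_h$, which completes the proof. ∎

### 2.6. Invertibility and the dichotomy

**Proposition 2.11** (Almost invertibility). *Let $0<\varepsilon<\min(1,A_{\min}/3)$. If $T\in\mathcal S$ is large and $\xi(T)$ is small enough, then $\sigma_T\cdot\mathrm{pt}\neq0$ in $X_{T-\varepsilon}$. Moreover there is $\tau\in X_{-T+\varepsilon}$ with $\sigma_T\tau=1\in X_\varepsilon$.*

*Proof.* Choose $s\in(-C-2,-C-1)$ outside $\operatorname{Spec}$. Proposition 2.9 applies to $g=0$ and the window $(s,-\varepsilon]$, since the segment meets the walls only at points $[kA_y]$ with $k\ne0$.

Fix a large $T_0=k_0A_x\in\mathcal S$ with small $\xi(T_0)$. The class $\partial\check x^{-k_0}$ has degree $-d(T_0)-n$. By (L1), there is no local homology of that degree at actions in $(-T_0-\varepsilon,-T_0)$. So this class comes from some $\gamma\in X_{-T_0-\varepsilon}$.

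Put $\lambda=-\xi(T_0)/2$. Consider the indices $a=kA_x$ with
$$a+T_0\in\mathcal S,\qquad \xi(a)<\lambda,\qquad p\nmid k,\qquad a\in\bigcup_{j\geq1}p^jI .$$
By Lemmas 2.4 and 2.7 they are cofinal in the system defining $M_\lambda$.

The angles of $x^k$, like those of $x^{-k_0}$, are small and negative. So the index condition in (L3) holds, and $\sigma_{a+T_0}\gamma$ maps to $\pm\partial\check x^k$ in $X_{a-}$. This class is nonzero by Lemma 2.6. By (G3), $\sigma_{a+T_0}\gamma$ cannot come from $X_{a+s}$, so it is nonzero in $M(a)$. Thus $\gamma$ defines a nonzero element of $M_\lambda$.

By Proposition 2.9, its image in $M_{2\xi(T)}$ is nonzero. That image is represented by $\sigma_T\sigma_{T_0}\gamma\in X_{T-\varepsilon}$. The class $\sigma_{T_0}\gamma$ lies in $X_{-\varepsilon}$, so it is a multiple of $\mathrm{pt}$. Hence $\sigma_T\cdot\mathrm{pt}\ne0$.

Apply (G4) at a regular value just above $T-\varepsilon$. It gives a class $\tau$, of action just below $-T+\varepsilon$, with $\sigma_T\tau\cdot\mathrm{pt}\ne0$. By (G1), $\sigma_T\tau$ is a nonzero multiple of $1$. Rescale $\tau$ and continue it to $X_{-T+\varepsilon}$. ∎

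*Proof of Theorem 1.2.* Assume that the first alternative fails, so that everything above applies.

*Step 1: from the core to the whole theory.* Fix $t>0$ outside $\operatorname{Spec}$. Choose $\varepsilon$ so that $[t-\varepsilon,t+2\varepsilon]$ misses $\operatorname{Spec}$. Take $T\in\mathcal S$ large with $\xi(T)$ small, and consider
$$X_t\xrightarrow{\ \sigma_T\ }X^\rho_{t+T}\xrightarrow{\ \tau\ }X_{t+\varepsilon}\xrightarrow{\ \sigma_T\ }X^\rho_{t+T+\varepsilon}.$$
The maps $\sigma_T$ land in the cores because $t$ is fixed and the gaps (2.1) are arbitrarily wide.

Both composites of two consecutive arrows are continuation maps. The first is an isomorphism by the choice of $\varepsilon$. So is the second, because no iterate from $\mathcal Y$ has action in $(t+T,t+T+\varepsilon]$. Hence $X_t\cong X^\rho_{t+T}$.

We may choose $T$ with $t+T\in p^jI$. Then $\dim X_t=D_{\max}$. Taking $t<A_{\min}$ shows that $D_{\max}=1$. So $X_t$ is one-dimensional for every $t\ge0$, and its degree is within $R_0+1$ of $\rho t$. This holds over $\mathbb F_p$ for all large $p$. The integral homology is finitely generated, so it holds over $\mathbb Q$ too.

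*Step 2: one action value.* Fix a positive $a\in\operatorname{Spec}$. Take $p>a/A_{\min}$ so large that the homology groups at $a$ have the same dimensions over $\mathbb F_p$ and $\mathbb Q$.

The modules $H^h(X_{a-})$ and $H^h(X_a)$ are free of rank one. By (E4), $u$ kills $H^h(L_a)$. So the map between them is a nonzero multiple of $1$ or of $u$.

In the first case $L_a=0$. In the second the degree rises by $2$ and $H^h(L_a)\cong H^*(G)/(u)$. This module is indecomposable, so exactly one orbit of action $a$ is visible. Starting from degree $n$ at $t=0$, we obtain the asserted local homology of the $j$-th visible orbit.

*Step 3: counting.* By Step 1, the difference between mean index and $\rho$ times action is bounded on visible orbits. By (L2), large prime iterates of a visible orbit are visible. So every visible orbit is an iterate of a member of $\mathcal Y$.

For $T$ as in Proposition 2.11, $X_{T-\varepsilon}$ has degree $d-n$ and $X_{T+\varepsilon}$ has degree $d+n$. Hence exactly $n$ visible orbits have action in $(T-\varepsilon,T+\varepsilon]$. Since $2\varepsilon<A_{\min}$, they are iterates of distinct simple orbits. ∎

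## 3. Nondegenerate hypersurfaces

A nondegenerate simple orbit is *alternating* if its even iterates are not good. Such an orbit has a pair of negative real eigenvalues.

**Corollary 3.1.** *Let $\Sigma$ be nondegenerate. Suppose that a positively non-resonant elliptic orbit has finitely many $R$-companions for every $R$. Then $\Sigma$ has finitely many simple closed orbits, and exactly $n$ of them are not alternating. The $j$-th good orbit has index $n+2j-1$.*

*Proof.* The visible orbits are the good ones, and simple orbits are good. So every simple orbit lies in $\mathcal Y$. Each has exactly one iterate in the window $(T-\varepsilon,T+\varepsilon]$ of Step 3. That iterate is even, so it is visible exactly when the orbit is not alternating. ∎

*Proof of Theorem 1.1.* Suppose that a non-resonant elliptic orbit $x$ has finitely many $R$-companions for every $R$. We show that there are exactly $n$ simple orbits. Their number is finite by Corollary 3.1. A nondegenerate Reeb flow on $S^3$ has two or infinitely many simple orbits [CHP], so we may assume $n\ge3$. It remains to exclude alternating orbits.

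Give the non-alternating orbits $x_1,\dots,x_n$ the *frequencies* $w_i=1/A_{x_i}$. Give each alternating orbit $y$ the frequency $v_y=1/(2A_y)$. For a simple orbit $z$ and odd $k>0$, put $t=kA_z$. Corollary 3.1 and the iteration formula [Lo] give
$$n-1+2\sum_i\lfloor tw_i\rfloor+2\sum_y\lfloor tv_y+\tfrac12\rfloor=\mu(z^k)=kh_z+\sum_{j=1}^{n_z}\bigl(2\lfloor k\theta_{z,j}\rfloor+1\bigr). \tag{3.1}$$
Here $h_z$ is an integer and the $\theta_{z,j}$ are irrational angles of $z$. We have $n_z\le n-1$, and $n_z\le n-2$ if $z$ is alternating.

Subtract the common linear term in $k$. Both sides become piecewise continuous functions of $[kA_z]$ on a union of components of $\mathbb T_z$. They agree on a dense set, so their jumps agree. A term with frequency $w$ jumps along parallel hypersurfaces. Their direction is given by the rational line spanned by $w$ in $\mathbb R/\mathbb QA_z^{-1}$, and there are no jumps if $w$ is zero there.

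Let $V$ be the rational span of the frequencies. Let $\Gamma\subset V\otimes\mathbb R$ be the cone they generate. It contains no line, because the frequencies are positive.

First take $z=x$. By non-resonance, the terms on the right of (3.1) jump in distinct directions and cannot cancel. Each direction must therefore occur on the left. So all $\theta_j/A_x$ lie in $V$, and $\dim V\ge n$.

Next let the frequency of $z$ span an extremal ray of $\Gamma$. There is a direction in $\mathbb T_z$ along which the arguments of all the jumping terms on the left increase. So these terms cannot cancel. Therefore:

$(*)$ *The nonzero images of the frequencies in $V/\mathbb QA_z^{-1}$ lie on at most $n_z$ lines.*

It follows that $\dim V=n$ and $n_z=n-1$, so $z$ is not alternating. The cone $\Gamma$ has at least $n$ extremal rays. Thus $w_1,\dots,w_n$ is a basis of $V$ spanning those rays, and no $v_y$ lies on any of them.

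If an alternating orbit $y$ existed, $v_y$ would have at least two nonzero coordinates in this basis. Since $n\ge3$, there is an $i$ such that this remains true modulo $w_i$. Then $v_y$ and the $w_j$ with $j\ne i$ give $n$ distinct lines modulo $w_i$. This contradicts $(*)$ for $z=x_i$. ∎

## Appendix A. The finite-dimensional model

### A.1. The spaces

Write $\Sigma=\{H=1\}$ with $H$ positively homogeneous of degree $2$. The flow $\varphi^t$ of $\dot z=i\nabla H$ extends the Reeb flow. For $|\tau|\le\delta_0$, with $\delta_0$ small, there is a $2$-homogeneous function $f_\tau$ such that
$$\varphi^\tau z-z=i\nabla f_\tau(w),\qquad w=\tfrac12(z+\varphi^\tau z).$$
It is $C^{1,1}$, and smooth away from $0$. It satisfies $f_0=0$, $f_{-\tau}=-f_\tau$ and $\partial_\tau f_\tau(w)=H(z)\ge c|w|^2$ for some $c>0$.

For even $m$, put $E_m=\{w\in(\mathbb C^n)^m:\sum_j(-1)^jw_j=0\}$. A word $w\in E_m$ is the sequence of edge midpoints of a closed polygon $v_0,\dots,v_m=v_0$, where $v_0$ is arbitrary. For $\tau\in[-\delta_0,\delta_0]^m$ set
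$$F(\tau,w)=\tfrac12\sum_j\omega(v_{j-1},v_j)-\sum_jf_{\tau_j}(w_j),\qquad\omega(a,b)=\langle ia,b\rangle .$$
This is independent of $v_0$ and invariant under cyclic rotation. Taking $v_0=0$ shows that it is additive under concatenation of words. It is therefore additive under insertion of one word into another.

Define $z_j$ by $w_j=\frac12(z_j+\varphi^{\tau_j}z_j)$. Differentiating in the vertices shows that $w$ is critical for $F(\tau,\cdot)$ exactly when $z_{j+1}=\varphi^{\tau_j}z_j$ cyclically. So critical points correspond to fixed points of $\varphi^{\sum\tau_j}$. A nonzero critical point has all $w_j\ne0$, and $F$ is smooth near it.

Put
$$N_t=\{(\tau,w):\textstyle\sum_j\tau_j\le t,\ F(\tau,w)\le0\},\qquad |t|<m\delta_0 .$$
Define $X_t$ and $X_{(s,t]}$ to be the Borel–Moore homologies of $N_t$ and $N_t\setminus N_s$, with degrees lowered by $n(m-1)$.

The function $F$ decreases in each $\tau_j$. For $t\notin\operatorname{Spec}$, the cones $\{F(\tau,\cdot)\le0\}$ form a locally trivial family over the convex set $\sum\tau_j=t$, and their links are compact manifolds with boundary. So any one of these cones computes $X_t$, and the integral homology is finitely generated. Continuity of compactly supported sheaf cohomology gives $X_t=X_{t+\eta}$ for $t\in\operatorname{Spec}$ and small $\eta>0$. Likewise, a pair of tuples $\tau^-\le\tau^+$ computes a window.

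### A.2. Proof of Proposition 2.1

*Stabilization.* Append two steps with $\tau=0$ and a word in $E_2=\mathbb C^n$. With $v_0=0$, call the two new vertices $b=v_m$ and $a=v_{m+1}$. The new function depends on $a$ only through $\frac12\omega(b,a)$.

Over $b\ne0$, the new cone is a bundle of closed half-spaces, which has zero Borel–Moore homology. Over $b=0$, it is the old cone times $\mathbb C^n$. So stabilization is an isomorphism, and we use it to identify the groups for different $m$.

*Rotation.* Stabilization at places $j$ and $j+2$ induces the same map. To see this, take $m$ large and $\tau_{j+1}=\tau_{j+2}=0$. Normalize $(v_j,v_{j+1},v_{j+2})=(0,z,b)$. Replace this path by
$$0,\ z',\ sb,\ z'',\ b,\qquad sz'+(1-s)z''=z,\quad 0\le s\le1 .$$
For each $s$ this embeds a $\mathbb C^n$-bundle over $E_m$ into $E_{m+2}$, preserving $F$. The values $s=0$ and $s=1$ give the two stabilizations.

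Rotation by two places carries stabilization at the end to stabilization at the beginning. It therefore acts trivially on homology.

*(G1) and (G2).* For $m=2$ we have $F=-f_{\tau_1}-f_{\tau_2}$. The cone is $\mathbb C^n$ for small $t\ge0$ and $\{0\}$ for small $t<0$. Together with A.1 this gives (G1).

Concatenation $N_s\times N_t\to N_{s+t}$ defines an associative product compatible with the filtration. Multiplication by $1$ is stabilization. Rotation invariance gives commutativity. It also shows that insertion at any even place induces the product.

*(G3).* Take a constant positive tuple $\tau$. Replace each $f_{\tau_j}$ by $c\tau_j|w|^2$ to obtain a quadratic form $Q$. Then
$$\{F(0,\cdot)\le0\}\subset\{Q\le0\}\subset\{F(\tau,\cdot)\le0\}.$$
For large $m$, $Q$ generates a rotation through an angle greater than $2\pi$, which we may take outside $2\pi\mathbb Z$. The middle cone then has homology only in a degree at least $3n$. So $1$ dies at some time $C$. Continuation by $C$ is multiplication by the image of $1$, which proves (G3).

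*(G4).* Let $\tau$ have sum $t$. Let $\tau'$ be slightly larger in every entry, with sum $t+\delta$. A bar denotes reversal of a word. Since $F(-\bar\tau',\bar w)=-F(\tau',w)$, the cone $\{F(\tau',\cdot)\ge0\}$ computes $X_{-t-\delta}$.

Consider the subspace $B=\{w\bar w:w\in(\mathbb C^n)^m\}\subset E_{2m}$. On $B$ the area term vanishes, so the concatenated function is positive on $B\setminus0$. Intersection with $B$ therefore defines a functional on $X_{-\delta}$, supported in degree $-n$.

The subspace $B$ meets $E_m\times E_m$ transversally, along the graph of reversal. So this functional evaluates a product as the linking number of cycles in the links of $\{F(\tau,\cdot)\le0\}$ and $\{F(\tau',\cdot)\ge0\}$. These links are complementary in the sphere up to deformation. The pairing is perfect by Alexander duality. ∎

### A.3. Proof of Proposition 2.2

Use the tuples $(t/m,\dots,t/m)$. On the relevant part of the unit sphere, the equation $F=0$ defines $t$ as a function of $w$. Its sublevel sets are the links of our cones. Its critical set at a level $a\ne0$ consists of one circle for each orbit of action $a$. We define $L(y^k)$ as the local homology of that circle, with the degree shifts coming from the cone and the normalization. The splitting of $L_a$ follows.

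We use the identification of the Morse index of a generating function with the Maslov index [Vi, Th]. Here it says that the Hessian of $F$ at $y^k$ has index $n(m-1)+\mu_-(y^k)-1$ and nullity $\mu_+-\mu_-+2$. The two extra null directions are the radial and Reeb directions. The usual statement is for an odd number of steps. Adding an identity step to our model produces that generating function, and changes the Hessian only by a nondegenerate form of signature zero.

*(L1) and (L2).* Apply the splitting lemma along the circle, as in [GM]. It gives the range of degrees. The homology in degree $\mu_++1$ is nonzero exactly when two conditions hold: the circle is a strict local maximum on the characteristic manifold, and the negative bundle over that manifold has orientable total space. In that case, let $Z$ be the cone on this total space. Its fundamental class is $\hat y^k$, and $F<0$ on $Z$ away from the critical cone.

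For an $l$-fold repeated tuple, $\mathbb Z_l$ acts on $E_{lm}$ with fixed space $E_m$. If the nullities agree, the Hessian is nondegenerate normal to $E_m$. By the equivariant Morse lemma with parameters, the local pair of $y^{lk}$ is the Thom pair of the negative normal bundle over the local pair of $y^k$.

This bundle has no invariant vectors. For odd $l$, the action makes it complex. For even $l$, it is the sum of a complex bundle and the bundle for $l=2$. This proves (L2).

Now let $y^k$ be nondegenerate. If $k$ is odd, rotation by half the word acts freely on the circle. The negative bundle is then pulled back under a double cover, so it is orientable. For $k=2$, rotation by a quarter of the word covers a half-turn of the circle and squares to $-1$ on the negative normal bundle. That bundle is therefore orientable exactly when its rank is even, that is, when $y^2$ is good. The other even $k$ follow from (L2).

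*(L3).* Represent local classes by conical cycles on which $F<0$ away from the critical cones. A concatenation of two critical words is critical only when they start at the same point of the same orbit. If the simple orbits differ, the product cycle contains no nonzero critical point, and the gradient flow pushes it below level $0$. If they agree, the same argument shows that only $y^{k+l}$ contributes.

Under the index hypothesis, the dimension of $Z\times Z'$ equals the index plus the nullity of the Hessian at $y^{k+l}$. Its tangent space there is nonpositive for the Hessian. Take a small disc through a critical point, of dimension the positive index, with positive definite Hessian and with $F>0$ off the center. It meets $Z\times Z'$ only at the center, and transversally. So the product is $\pm\hat y^{k+l}$.

For $\check y^l$, replace $Z'$ by the cone on one fiber of the negative bundle. Replace the disc by the union of the positive discs along the critical circle. There is again one intersection point. It is transverse, because the direction of the circle is not tangent to the new $Z'$. ∎

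### A.4. Proof of Proposition 2.3

Let $G$ rotate words of length $pm$ by $m$ places. It acts trivially on homology by A.2. The fixed set of $N_{pt}$ is $N_t$.

*(E1) and (E2).* Concatenation is an equivariant map of pairs
$$(N_t,N_{t-\eta})^p\longrightarrow(N_{pt},N_{pt-\eta}).$$
Define $P(\alpha)$ as the image of Steenrod's class $\alpha^{\otimes p}$, and do the same in the absolute case. The cross terms in a $p$-th power are transfers, which vanish in Tate homology.

A second equivariant map inserts $p$ words from $N_T$, one before each of the $p$ blocks of a word. Evaluating it on $\beta^{\otimes p}$ defines $S_\beta$. By A.2 it induces multiplication by $\pm\beta^p$. Inserting and then concatenating gives the same word as concatenating and then inserting. Hence $S_\beta P(\alpha)=\pm P(\beta\alpha)$.

For a finite pointed complex $Y$, classical localization [Br] identifies $\widehat H(Y^{\wedge p})$ with $\tilde H_*(Y)\otimes\widehat H^*(G)$. Under this identification, $\alpha^{\otimes p}$ is a nonzero multiple of $u^e\alpha$ plus terms involving classes of lower degree. This is dual to the formula defining the Steenrod powers [SE]. Concatenation restricts to the identity of $N_t$ on fixed sets. In particular, $P(\mathrm{pt})$ is a generator.

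*(E3).* Apply the same formula to a thin window, which splits by orbits. By A.3, the piece for $y^{pk}$ is the Thom pair of a complex $G$-bundle over the piece for $y^k$. This gives freeness and the classes $\operatorname{Th}\alpha$.

The base of the bundle retracts to a circle, so its weight summands are trivial. Its equivariant Euler class is thus a nonzero multiple of a power of $u$. The inclusion of the fixed set sends $\alpha$ to this Euler class times $\operatorname{Th}\alpha$, which gives the formula for $P$.

*(E4).* If $p\nmid k$, then $G$ acts freely near the critical circle. So $H^h(L(y^k))$ is the homology of the quotient pair, and the map to $L(y^k)$ is the transfer. The class $u$ acts through the second cohomology of a circle, which is zero.

Choose $Z$ invariant. Then $[Z]$ is the transfer of $[Z/G]$. In the nondegenerate case, the transfer of the bottom class is $p\check y^k=0$. ∎

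## Notation guide

| Symbol | Meaning | Subsection |
|---|---|---|
| $\rho$, $\mathcal Y$ | The ratio $\Delta(x)/A_x$; the simple orbits with that ratio | 1.1, 2.2 |
| $X_t$, $X_{(s,t]}$, $L_a$ | Filtered, window and local homology | 2.1 |
| $P$, $S_\beta$ | Equivariant power; equivariant multiplication | 2.1 |
| $X^\rho_t$, $D(t)$ | The core and its dimension | 2.2, 2.3 |
| $\mathbb T$, $\mathbb T_y$, $\xi(T)$ | Torus of positions; wall; small lift of $[T]$ | 2.2 |
| $\mathcal C$, $\mathcal S$, $\sigma_T$ | Cone; times admitting lifts; translation classes | 2.4 |
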